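\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{question}{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Orth}{\mathrm{O}}

\title[Non-algebraic minimal hypersurfaces]
{Non-algebraic minimal hypersurfaces in spheres of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\setlength{\parindent}{0pt}
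\setlength{\parskip}{\medskipamount}

\begin{abstract}
For every $n\geq4$, we show that $\Sphere^n$ contains infinitely many
closed embedded minimal hypersurfaces that are not algebraic. Together
with the theorem of Heller and Heller for $n=3$, this answers Hsiang's
question of 1967 in every dimension. We also show that the equator and
the Clifford products are the only algebraic examples among the closed
embedded $\Orth(p)\times\Orth(q)$-invariant minimal hypersurfaces of
$\Sphere^{p+q}$, assuming a mirror symmetry in the case of hypertori.
The proof continues the hypersurface analytically to a membrane in
de~Sitter space that collapses infinitely often.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The most familiar closed minimal hypersurfaces of the round sphere
$\Sphere^n$ are the equator and the Clifford products
\[
 \Sphere^a\Bigl(\sqrt{\tfrac{a}{n-1}}\Bigr)\times
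 \Sphere^{n-1-a}\Bigl(\sqrt{\tfrac{n-1-a}{n-1}}\Bigr).
\]
They are cut out by a linear and by a quadratic equation, respectively.
All minimal isoparametric hypersurfaces satisfy polynomial equations as
well~\cite{Munzner}.

Hsiang~\cite[Problem~3]{Hsiang67} asked in 1967 whether this is a
general fact, or whether $\Sphere^n$ has closed embedded minimal
hypersurfaces that are not algebraic. For $n=3$ the question was
recently answered by L.~Heller and S.~Heller~\cite{HellerHeller}, who
proved that none of Lawson's surfaces $\xi_{k,l}$~\cite{Lawson} of
genus at least two is algebraic. Their theorem does not decide any
other dimension. The suspension of a Lawson surface is singular, and
the family of flat connections used in their proof is special to
surfaces. Here we answer the question for all $n\geq4$. We also
determine the algebraic members of a classical family of equivariant
examples.

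\begin{maintheorem}
Let $n\geq4$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}
\item The sphere $\Sphere^n$ contains infinitely many pairwise
non-congruent closed embedded minimal hypersurfaces $M$ that are not
algebraic: a polynomial that vanishes on $M$ vanishes on all of
$\Sphere^n$. For each $a$ with $1\leq a\leq\min\{4,n-3\}$, they can be
chosen diffeomorphic to $\Sphere^a\times\Sphere^{n-1-a}$.
\item Let $n=p+q$ with $p,q\geq2$, and let
$M\subset\Sphere^n\subset\R^p\oplus\R^q\oplus\R$ be a closed connected
embedded minimal hypersurface invariant under
$\Orth(p)\times\Orth(q)$. If $M$ is diffeomorphic to
$\Sphere^1\times\Sphere^{p-1}\times\Sphere^{q-1}$, assume that it is
also invariant under the reflection in the last coordinate. Then $M$
is algebraic if and only if it is an equator or a Clifford product.
\end{enumerate}
\end{maintheorem}

Earlier work on these hypersurfaces concerns their existence and rests
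on the equivariant method of Hsiang and Lawson~\cite{HsiangLawson}.
Hsiang~\cite{Hsiang83} found non-equatorial embedded minimal
hyperspheres with $\Orth(p)\times\Orth(q)$ symmetry, including
infinitely many in $\Sphere^4$, and so gave a negative answer to
Chern's spherical Bernstein problem. Mirror symmetric hypertori
$\Sphere^1\times\Sphere^{p-1}\times\Sphere^{q-1}$ were constructed by
Carlotto and Schulz~\cite{CarlottoSchulz} for $p=q$, and by Firester
and Tsiamis~\cite[Theorem~1.2]{FiresterTsiamis} for all $p,q\geq2$;
see also~\cite{LaiWei}. By part~(2), every one of these hyperspheres
and hypertori is non-algebraic.

Hsiang~\cite{Hsiang87} also constructed infinitely many closed
embedded minimal hypersurfaces in every sphere. The examples in
part~(1) come from his method, and we claim no novelty for their
existence. Non-algebraic equivariant examples that are immersed but
not embedded were given in $\Sphere^3$ by Bryant~\cite{Bryant}.

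Our approach is to change the signature of the metric. The
hypersurfaces above are generated by a profile curve in $\Sphere^2$,
which solves a second-order equation with, in general, no known first
integral. Where the curve meets a coordinate circle orthogonally, we
can make one coordinate imaginary. The result is a timelike minimal
hypersurface of a pseudo-sphere; for a mirror, this is a membrane in
de~Sitter space. The motion of round membranes, and the potential
barrier that separates collapse from expansion, are well known in
physics; see~\cite{LarsenLousto}. We show that a membrane starting
inside the barrier continues analytically through each collapse and
never escapes. This is incompatible with a polynomial equation.

\noindent\textbf{Outline of the proof.}
Let $(x,y,z)$ be the radii in a splitting
$\R^{n+1}=\R^{a+1}\oplus\R^{b+1}\oplus\R^{c+1}$. Suppose that the
profile curve meets the circle $y=0$ orthogonally at a point with
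\begin{equation}\label{eq:subcritical-intro}
 0<x^2<\frac{a}{n-1}.
\end{equation}
We describe its continuation to imaginary $y$ by a radius $\rho$ and
an energy $E$. Together they satisfy a system that is regular at
$\rho=0$, and $E$ does not increase. It follows that $\rho$ exists
for all time and has arbitrarily large zeros. The complexified profile
curve therefore meets the plane $x=0$ in infinitely many points, and
the hypersurface is not algebraic (Theorem~\ref{thm:criterion}). The
bound in~\eqref{eq:subcritical-intro} is sharp, since equality gives a
Clifford product.

It remains to find such a point. The examples in part~(1) have one by
construction. For part~(2) we show that the reverse inequality makes
the profile curve concave in the squared coordinates
(Lemma~\ref{lem:concavity}). Together with embeddedness, this forces
\eqref{eq:subcritical-intro} to hold somewhere, up to a permutation of
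the coordinates.

\textbf{Plan of the paper.}
Section~\ref{sec:preliminaries} sets up the profile equation and
constructs the hypersurfaces of part~(1).
Section~\ref{sec:functions} studies $\rho$ and $E$ and proves the
criterion for non-algebraicity. Section~\ref{sec:embedded} treats
embedded profile curves and ends with the proof of the Main Theorem.

\section{Preliminaries}\label{sec:preliminaries}

This section collects the conventions and the facts about equivariant
minimal hypersurfaces that are used later.

\subsection{Algebraic hypersurfaces in \texorpdfstring{$\Sphere^n$}{Sn}}

We follow the convention of~\cite{HellerHeller}.

\begin{definition}
A hypersurface $M\subset\Sphere^n$ is \emph{algebraic} if it lies in
the zero set of a real polynomial on $\R^{n+1}$ whose restriction to
$\Sphere^n$ is not zero.
\end{definition}

\begin{remark}
If a real analytic function near $0\in\R^{n+1}$ vanishes on the cone
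over $M$, then so does each homogeneous term of its Taylor series. The
Main Theorem thus gives, for every $n\geq4$, minimal hypercones in
$\R^{n+1}$ with an isolated singularity that lie in no proper real
analytic subset near the vertex.
\end{remark}

\subsection{Profile curves}\label{sec:profiles}

Fix integers $a,b,c\geq0$ with $a+b+c=n-2$, and write
$\R^{n+1}=\R^{a+1}\oplus\R^{b+1}\oplus\R^{c+1}$. We call $a,b,c$ the
\emph{multiplicities} of the coordinates $x,y,z$ on $\Sphere^2$.
Coordinates of positive multiplicity are taken to be nonnegative. A
curve $\gamma=(x,y,z)$ in $\Sphere^2$ generates the hypersurface
\[
 M_\gamma=\{(xe_1,ye_2,ze_3):(x,y,z)\in\gamma\}\subset\Sphere^n.
\]
Here $e_i$ runs through the unit vectors of the $i$-th summand, except
that $e_i=1$ if this summand is a line. The circle on which a
coordinate vanishes is called a \emph{wall} if the multiplicity is
positive, and a \emph{mirror} otherwise.

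By~\cite{HsiangLawson}, $M_\gamma$ is minimal away from the walls if
and only if $\gamma$ is a geodesic of $(x^ay^bz^c)^2g_{\Sphere^2}$. We
then call $\gamma$ a \emph{profile curve}. In terms of spherical
arclength and a unit normal $\nu$ of $\gamma$ in $\Sphere^2$, the
condition is
\begin{equation}\label{eq:profile}
 \ddot\gamma=-\gamma+\kappa\nu,\qquad
 \kappa=a\frac{\nu_1}{x}+b\frac{\nu_2}{y}+c\frac{\nu_3}{z},
\end{equation}
where terms of multiplicity zero are omitted. The principal curvatures
of $M_\gamma$ are $\kappa$, $-\nu_1/x$, $-\nu_2/y$, $-\nu_3/z$, with
multiplicities $1,a,b,c$. The whole setting is invariant under
permuting the coordinates together with their multiplicities.

We use two Mercator charts. The first is
\begin{equation}\label{eq:chart}
 x=\tanh\xi,\qquad y=\frac{\sin\theta}{\cosh\xi},\qquad
 z=\frac{\cos\theta}{\cosh\xi}.
\end{equation}
In it the weighted metric is
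$A(\xi)^2U(\theta)^2(\dd\xi^2+\dd\theta^2)$, where
\[
 A(\xi)=\frac{\sinh^a\xi}{\cosh^{n-1}\xi},\qquad
 U(\theta)=\sin^b\theta\,\cos^c\theta.
\]
A graph $\xi(\theta)$ is therefore a profile curve if and only if
\begin{equation}\label{eq:xi}
 \frac{\xi''}{1+\xi'^2}=\frac{A'}{A}(\xi)-\frac{U'}{U}(\theta)\,\xi',
 \qquad \frac{A'}{A}(\xi)=a\coth\xi-(n-1)\tanh\xi.
\end{equation}
For $a\geq1$, the function $A'/A$ is strictly decreasing on
$(0,\infty)$. Its zero $\xi_*$ is given by $\tanh^2\xi_*=a/(n-1)$, and
the constant solution $\xi_*$ generates a Clifford product.

The second chart is $z=\tanh\zeta$, $x=\cos\phi/\cosh\zeta$,
$y=\sin\phi/\cosh\zeta$. Put
\[
 \beta(\phi)=b\cot\phi-a\tan\phi,\qquad
 k(\zeta)=(n-1)\tanh\zeta-c\coth\zeta.
\]
The equations for graphs $\phi(\zeta)$ and $\zeta(\phi)$ are
\begin{equation}\label{eq:graphs}
 \frac{\phi''}{1+\phi'^2}=\beta(\phi)+k(\zeta)\,\phi',\qquad
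 \frac{\zeta''}{1+\zeta'^2}=-k(\zeta)-\beta(\phi)\,\zeta'.
\end{equation}
For $a,b\geq1$, the function $\beta$ is strictly decreasing on
$(0,\pi/2)$. It has one zero $\phi_*$, with
$\beta'(\phi_*)=-2(a+b)$, and $\phi\equiv\phi_*$ is a solution.

\subsection{Initial values on a wall}

The following standard lemma applies to~\eqref{eq:xi} and to both
equations in~\eqref{eq:graphs}.

\begin{lemma}\label{lem:ivp}
Let $W(t)=t^mW_0(t)$, where $m\geq0$ is an integer and $W_0$ is even
and real analytic with $W_0(0)\ne0$. Let $f(u,\varepsilon)$ be real
analytic. Then the problem
\[
 \frac{u''}{1+u'^2}=f(u,\varepsilon)-\frac{W'}{W}u',\qquad
 u(0)=u_0,\quad u'(0)=0,
\]
has a unique local solution that is $C^1$ up to $t=0$. It is even in
$t$ and real analytic in $(t,u_0,\varepsilon)$, and
$(1+m)u''(0)=f(u_0,\varepsilon)$.
\end{lemma}

\begin{proof}
With $s=u'/\sqrt{1+u'^2}$, the equation becomes
$(Ws)'=Wf\sqrt{1-s^2}$. The problem is thus equivalent to
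\[
 \begin{aligned}
 u(t)&=u_0+t\int_0^1\frac{s}{\sqrt{1-s^2}}(t\tau)\,\dd\tau,\\
 s(t)&=t\int_0^1\frac{\tau^mW_0(t\tau)}{W_0(t)}
       \bigl(f(u,\varepsilon)\sqrt{1-s^2}\bigr)(t\tau)\,\dd\tau.
 \end{aligned}
\]
For small $\delta$, the right-hand side is a contraction near
$(u_0,0)$ in the supremum norm. This holds for continuous functions on
$[0,\delta]$, and also for functions holomorphic in $|t|<\delta$ and
in the parameters. The map preserves the class of pairs with $u$ even
and $s$ odd. The last formula follows by letting $t\to0$ in the
equation.
\end{proof}

In particular, a profile curve that meets a wall orthogonally, away
from the other walls, generates a smooth hypersurface there.

\subsection{Hsiang's hypersurfaces}\label{sec:hsiang}

The construction below follows the idea of~\cite{Hsiang83,Hsiang87}:
profile curves oscillate about an unstable minimal cone. We give the
proof because we need to know where the curves end.

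\begin{proposition}\label{prop:hsiang}
Let $1\leq a\leq4$, $b=1$ and $c=n-3-a\geq0$. There are numbers
$R_j\to\infty$ and profile curves $\gamma_j$, each a graph
$\phi=\phi_j(\zeta)$ over $[0,R_j]$, with the following properties.
The function $\phi_j$ takes values in $(0,\pi/2)$ on $[0,R_j)$. The
curve $\gamma_j$ meets $z=0$ orthogonally at $\zeta=0$, and it meets
$y=0$ orthogonally at $\zeta=R_j$.
\end{proposition}

\begin{proof}
We have $k(\zeta)\to a+2$ as $\zeta\to\infty$. Fix $\zeta_1>0$ such
that $k>0$ on $[\zeta_1,\infty)$. We shoot from both ends and match
the solutions at $\zeta_1$.

\textbf{Curves from the wall $y=0$.}
For $R>\zeta_1$, consider the solution $\zeta(\phi)$
of~\eqref{eq:graphs} with $\zeta(0)=R$ and $\zeta'(0)=0$. Since
$2\zeta''(0)=-k(R)<0$, it is initially a graph over $t=R-\zeta>0$.
Writing a dot for $\dd/\dd t$, we have
\[
 \frac{\ddot\phi}{1+\dot\phi^2}=\beta(\phi)-k(R-t)\,\dot\phi.
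\]
The function $J=\cos^a\phi\,\sin\phi\,(1+\dot\phi^2)^{-1/2}$ satisfies
$\dot J=k\dot\phi^2J\geq0$. The sets $\{J\geq J_0\}$ with $J_0>0$ are
compact in $(0,\pi/2)\times\R$. Hence the solution continues as a
graph down to $\zeta=\zeta_1$. Let $\sigma(R)$ be the value of
$(\phi-\phi_*,\dot\phi)$ there. It is continuous in $R$, and it is
nonzero because the solution is not constant.

The coefficient $k(R-t)$ is analytic in $t$ and
$\varepsilon=e^{-2R}$, also at $\varepsilon=0$. By
Lemma~\ref{lem:ivp} and continuous dependence, our solutions converge
in $C^1_{\mathrm{loc}}(0,\infty)$, as $R\to\infty$, to a nonconstant
solution $\phi_\infty$ of the autonomous equation with $k=a+2$. By
LaSalle's principle applied to $J$, the pair
$(\phi_\infty,\dot\phi_\infty)$ tends to $(\phi_*,0)$, which is the
unique maximum point of $J$. Since $J$ is nondecreasing along each
solution, it follows that $\sigma(R)\to0$.

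The linearization at $(\phi_*,0)$ has characteristic polynomial
$\mu^2+(a+2)\mu+2(a+1)$. Its discriminant $a^2-4a-4$ is negative, so
$\phi_\infty-\phi_*$ has infinitely many simple zeros. The number of
zeros of $\phi-\phi_*$ on $(0,R-\zeta_1)$ therefore tends to infinity
with $R$. Choose the continuous argument of $(\phi-\phi_*,\dot\phi)$
that lies in $(\pi/2,\pi)$ for small $t$. It is continuous in $(R,t)$,
and it crosses the values $\pi/2+\pi\Z$ only downwards. Thus
$\arg\sigma(R)\to-\infty$.

\textbf{Curves from $z=0$.}
For small $s$, the solution $\phi(\zeta)$ of~\eqref{eq:graphs} with
$\phi(0)=\phi_*+s$ and $\phi'(0)=0$ exists on $[0,\zeta_1]$ and stays
near $\phi_*$. Let $\tau(s)$ be the value of $(\phi-\phi_*,-\phi')$ at
$\zeta_1$. Then $\tau$ is smooth and $\tau(0)=0$. Moreover
$\tau'(0)\ne0$, since $\partial_s\phi$ is a nonzero solution of the
linearized equation. So for small $s>0$ the modulus $|\tau(s)|$ is
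strictly increasing, and $\tau(s)$ has a bounded continuous argument.

\textbf{Matching.}
For large $R$, define $s(R)>0$ by $|\tau(s(R))|=|\sigma(R)|$. The
continuous function $\arg\sigma(R)-\arg\tau(s(R))$ tends to $-\infty$.
It therefore lies in $2\pi\Z$ along a sequence $R_j\to\infty$. For
these values the two solutions join to form $\gamma_j$.
\end{proof}

\section{The functions \texorpdfstring{$\rho$ and $E$}{rho and E}}
\label{sec:functions}

In this section we continue a profile curve to imaginary values of its
parameter and deduce a local criterion for non-algebraicity
(Theorem~\ref{thm:criterion}).

\subsection{Definition and analytic continuation}

\begin{definition}\label{def:subcritical}
Suppose that a profile curve meets a wall or a mirror orthogonally at
some point. We call this point \emph{subcritical} if one of the two
other coordinates, say $x_i$ with multiplicity $a_i$, satisfies
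$0<x_i^2<a_i/(n-1)$ there.
\end{definition}

Let $\gamma$ have a subcritical point. After a permutation, and a
reflection in a mirror if necessary, we may assume that this point is
$(x_0,0,z_0)$, with $x_0,z_0>0$ and $x_0^2<a/(n-1)$. In particular
$a\geq1$, while $b$ and $c$ may be zero. By Lemma~\ref{lem:ivp},
$\gamma$ is locally the graph of an even analytic solution
$\xi(\theta)$ of~\eqref{eq:xi} with
\[
 0<\xi_0:=\xi(0)<\xi_*.
\]

For small real $T$, define the \emph{radius} and the \emph{energy} by
\[
 \rho(T)=\xi(iT),\qquad E(T)=\frac{A(\rho)^2}{1-\dot\rho^2},
\]
where the dot now stands for $\dd/\dd T$. Both are real, because $\xi$
is even. At $\theta=iT$ we have $\xi'=-i\dot\rho$ and
$\xi''=-\ddot\rho$. Also $U'/U=-iK(T)$, where
\[
 K(T)=b\coth T+c\tanh T.
\]
Equation~\eqref{eq:xi} therefore becomes
\begin{equation}\label{eq:rho}
 \frac{\ddot\rho}{1-\dot\rho^2}=-\frac{A'}{A}(\rho)-K(T)\,\dot\rho.
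\end{equation}
The coefficient $K$ is nonnegative on $(0,\infty)$ and bounded on
$[1,\infty)$. Equation~\eqref{eq:rho} is singular at $\rho=0$, but
the singularity disappears when $E$ is taken as an additional unknown.

\begin{proposition}\label{prop:continuation}
The functions $\rho$ and $E$ extend real analytically to $[0,\infty)$.
There they satisfy $E>0$, $|\rho|\leq\xi_0$ and
\begin{equation}\label{eq:constraint}
 E\,(1-\dot\rho^2)=A(\rho)^2.
\end{equation}
Wherever $T>0$ and $\rho\ne0$, we have $|\dot\rho|<1$,
and~\eqref{eq:rho} holds.
\end{proposition}

\begin{proof}
Put $v=\dot\rho$. For small $T>0$, equation~\eqref{eq:rho} gives
\[
 \frac{\dot E}{E}=2v\frac{A'}{A}(\rho)+\frac{2v\dot v}{1-v^2}=-2Kv^2.
\]
Hence $(\rho,v,E)$ solves
\begin{equation}\label{eq:system}
 \dot\rho=v,\qquad
 \dot v=-\frac{A(\rho)A'(\rho)}{E}-Kv(1-v^2),\qquad
 \dot E=-2Kv^2E.
\end{equation}
Since $a$ is an integer, $A$ is real analytic on all of $\R$. So
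\eqref{eq:system} is a real analytic system on the region $T>0$,
$E>0$, with no restriction on $\rho$ or $v$. Let $(0,T_*)$ be the
maximal interval of our solution in this region.

The identity~\eqref{eq:constraint} holds for small $T$, and hence on
$(0,T_*)$ by analyticity. It implies $|v|\leq1$. As $E$ is
nonincreasing, it also implies
\[
 A(\rho)^2\leq E\leq E(0)=A(\xi_0)^2.
\]
The function $A^2$ is even and strictly increasing on $[0,\xi_*]$.
Thus $|\rho|$ never lies in $(\xi_0,\xi_*]$, and $|\rho|\leq\xi_0$ by
continuity. Finally, $\dot E\geq-2KE$, so $E$ cannot tend to zero in
finite time. It follows that $T_*=\infty$.

Where $\rho\ne0$, equation~\eqref{eq:constraint} gives $|v|<1$.
Eliminating $E$ from~\eqref{eq:system} then gives~\eqref{eq:rho}.
\end{proof}

\subsection{Infinitely many collapses}

\begin{proposition}\label{prop:zeros}
The function $\rho$ has arbitrarily large zeros.
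\end{proposition}

\begin{proof}
Suppose that $\rho\ne0$ on $[T_1,\infty)$ for some $T_1\geq1$. Since
\eqref{eq:rho} is invariant under $\rho\mapsto-\rho$, we may assume
that $0<\rho\leq\xi_0$ on this interval. Then
\[
 \frac{A'}{A}(\rho)\geq\delta:=\frac{A'}{A}(\xi_0)>0.
\]
Choose $\eta\in(0,1)$ with $\eta K\leq\delta/2$ on $[T_1,\infty)$.
Whenever $\dot\rho\geq-\eta$, equation~\eqref{eq:rho} gives
\[
 \frac{\dd}{\dd T}\operatorname{artanh}\dot\rho
 \leq-\delta+\eta K\leq-\frac\delta2.
\]
So $\dot\rho$ falls below $-\eta$ in finite time and stays there. This
contradicts $\rho>0$.
\end{proof}

\subsection{Algebraicity and a polynomial relation}

\begin{lemma}\label{lem:relation}
If $M_\gamma$ is algebraic, then there is a nonzero polynomial
$F\in\C[u_1,u_2]$ such that $F(e^{\rho(T)},e^T)=0$ for all $T\geq0$.
\end{lemma}

\begin{proof}
Let $P$ vanish on $M_\gamma$ but not at some point of $\Sphere^n$.
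Write this point as $(xe_1,ye_2,ze_3)$ and fix the vectors
$e_1,e_2,e_3$. The polynomial $Q(x,y,z)=P(xe_1,ye_2,ze_3)$ then
vanishes on $\gamma$, but not on all of $\Sphere^2$. Let $d$ be its
degree. Substitute~\eqref{eq:chart} into $Q$ and multiply by
$(1+e^{2\xi})^de^{-id\theta}$. The result has the form
$F(e^\xi,e^{-i\theta})$ with a nonzero polynomial $F$.

The holomorphic function $F(e^{\xi(\theta)},e^{-i\theta})$ vanishes
for small $\theta>0$, and hence near $\theta=0$ in $\C$. Setting
$\theta=iT$ proves the relation for small $T$. By
Proposition~\ref{prop:continuation}, it persists for all $T\geq0$.
\end{proof}

\begin{theorem}\label{thm:criterion}
If a profile curve $\gamma$ has a subcritical point, then $M_\gamma$
is not algebraic.
\end{theorem}

\begin{proof}
Suppose otherwise, and let $F$ be as in Lemma~\ref{lem:relation}.
Write $F=(u_1-1)^mF_1$ with $F_1(1,u_2)\not\equiv0$. Since $\rho$ is
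analytic and not identically zero, $F_1(e^{\rho(T)},e^T)=0$ for all
$T\geq0$. The nonzero polynomial $F_1(1,u_2)$ thus vanishes at
$u_2=e^T$ for every zero $T$ of $\rho$. By
Proposition~\ref{prop:zeros} there are infinitely many such points, a
contradiction.
\end{proof}

\begin{remark}
With $A=\xi^a$, $U=\theta^b$ and $K=b/T$, and with a relation
$F(\rho,T)=0$, the same proof applies in $\R^{a+1}\oplus\R^{b+1}$ for
$a,b\geq1$. No smallness condition is needed there, because $A$ is
increasing on $(0,\infty)$. In particular, the smooth leaves of the
minimal foliation around the Simons cone~\cite{BDG} are not algebraic.
\end{remark}

\section{Embedded profile curves}\label{sec:embedded}

We now show that embeddedness produces subcritical points. Until the
proof of the Main Theorem, let
\[
 a=p-1\geq1,\qquad b=q-1\geq1,\qquad c=0.
\]
Then $n-1=a+b+1$, and $k(\zeta)=(n-1)\tanh\zeta$ is odd and strictly
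increasing. The orbit space of $\Orth(p)\times\Orth(q)$ is the lune
$\{x,y\geq0\}\subset\Sphere^2$. It has two walls and the mirror $z=0$.

Let $M$ be a closed connected embedded invariant minimal hypersurface.
At each point, its normal line is invariant under the isotropy group.
Hence $M$ avoids the poles $x=y=0$, and over a wall its normal is
tangent to that wall. It follows that $M=M_\gamma$ for an embedded
profile curve $\gamma$ of one of two kinds:
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item a compact arc that meets the walls exactly at its endpoints, and
does so orthogonally;
\item a closed curve in the interior of the lune, in which case $M$ is
diffeomorphic to $\Sphere^1\times\Sphere^a\times\Sphere^b$.
\end{enumerate}
Assume that $M$ is not the equator $z=0$. By uniqueness
for~\eqref{eq:graphs} and Lemma~\ref{lem:ivp}, the curve $\gamma$ is
then transverse to the mirror and has no endpoint on it.

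\subsection{A concavity lemma}

Let $(x_1,x_2,x_3)$ be a permutation of $(x,y,z)$, with multiplicities
$(a_1,a_2,a_3)$. We use the squared coordinates
\[
 t=x_1^2,\qquad w=x_2^2,\qquad r=x_3^2=1-t-w.
\]
Consider a piece of profile curve with $t,w,r>0$ that is a graph
$w=w(t)$. Put
\[
 \alpha_3=w-tw',\qquad\alpha_1=\alpha_3+w',\qquad\alpha_2=\alpha_3-1.
\]
Along the curve, $\sum\alpha_ix_i^2=0$ and
$\sum\alpha_ix_i\dot x_i=0$, where the dot refers to arclength. The
unit normal is therefore given by
\[
 \nu_i=\frac{\alpha_ix_i}{\sqrt D},\qquad
 D=\sum_i\alpha_i^2x_i^2=tw'^2+w-\alpha_3^2.
\]
Since $\dot\gamma=\pm\gamma\times\nu$ and $\alpha_3-\alpha_2=1$, we
have
\begin{equation}\label{eq:speed}
 \dot x_1^2=\frac{wr}{D}.
\end{equation}

Differentiating $\sum\alpha_ix_i\dot x_i=0$ gives three terms with sum
zero. We have $\dot\alpha_2=\dot\alpha_3$ and
$\dot\alpha_1-\dot\alpha_3=2w''x_1\dot x_1$, so the first is
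\[
 \sum_i\dot\alpha_ix_i\dot x_i=2tw''\dot x_1^2=\frac{2twr}{D}\,w''.
\]
For the second we use $\dot x_i^2=1-x_i^2-\nu_i^2$. Each $\alpha_i$ is
a root of $\prod_j(\alpha-\alpha_j)$, which gives
$\sum\alpha_i^3x_i^2=D\sum\alpha_i+\alpha_1\alpha_2\alpha_3$. Hence
\[
 \sum_i\alpha_i\dot x_i^2=-\frac{\alpha_1\alpha_2\alpha_3}{D}.
\]
By~\eqref{eq:profile}, the third is
$\sum\alpha_ix_i\ddot x_i=\kappa\sqrt D=\sum a_i\alpha_i$. The profile
equation thus reads
\begin{equation}\label{eq:w}
 \frac{2twr}{D}\,w''=H,\qquad
 H:=\frac{\alpha_1\alpha_2\alpha_3}{D}-\sum_ia_i\alpha_i.
\end{equation}

The next lemma propagates the sign of $H$. An argument of this kind,
for a different quantity, is used
in~\cite[Proposition~2.2]{FiresterTsiamis} to locate profile curves
relative to the cone $\phi=\phi_*$.

\begin{lemma}\label{lem:concavity}
Let a profile curve leave the circle $x_1=0$ orthogonally at a point
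with
\[
 \frac{a_2}{n-1}<w_0:=w(0)<1.
\]
Then $w$ is an analytic function of $t$ near $t=0$, and
\begin{equation}\label{eq:slope}
 (1+a_1)\,w'(0)=a_2-(n-1)w_0<0.
\end{equation}
If the curve is a graph over $[0,t_1)$ on which $w$, $r$ and
$\alpha_1$ are positive, then
\[
 -1<w'<0,\qquad w''<0\qquad\text{on }[0,t_1).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ivp}, both $t$ and $w$ are analytic functions of
$\theta^2$ in the appropriately permuted chart~\eqref{eq:chart}, and
$\dd t/\dd(\theta^2)\ne0$ at $\theta=0$. This proves the analyticity.
At $t=0$ we have $D=wr=-\alpha_2\alpha_3$. Equation~\eqref{eq:w} gives
$H(0)=0$, which is~\eqref{eq:slope}.

Next, $\alpha_1'=(1-t)w''$ and $\alpha_2'=\alpha_3'=-tw''$, while
$D'=w'(1+w')+2t\alpha_1w''$. Therefore
\begin{equation}\label{eq:H}
 H'=S+Bw'',\qquad
 S=-\frac{\alpha_1\alpha_2\alpha_3\,w'(1+w')}{D^2},
\end{equation}
with an analytic function $B$ such that $B(0)=-1-a_1$. On the other
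hand, $H'(0)=2w''(0)$ by~\eqref{eq:w}. Thus
\begin{equation}\label{eq:second-derivative}
 (3+a_1)\,w''(0)=S(0).
\end{equation}

On $[0,t_1)$, the inequalities $\alpha_1=w+(1-t)w'>0$ and $r>0$ give
$w'>-1$. Hence $\alpha_3\leq w+t<1$, so $\alpha_2<0$. At points where
$w'<0$ we also have $\alpha_3>0$, and consequently $S<0$. In
particular, $w''(0)<0$ by~\eqref{eq:slope}
and~\eqref{eq:second-derivative}.

Suppose that $w''$ has a first zero $t_2\in(0,t_1)$. Then $w'(t_2)<0$,
so $H'(t_2)=S(t_2)<0$ by~\eqref{eq:H}. But~\eqref{eq:w} shows that
$H<0$ on $(0,t_2)$ and $H(t_2)=0$. This is a contradiction.
\end{proof}

\subsection{Arcs}

The first lemma is a case of the two-piece property, which is due to
Ros~\cite{Ros} in $\Sphere^3$; for all dimensions see Naff and
Zhu~\cite[Theorem~4]{NaffZhu}. For completeness we give a proof by a
two-point maximum principle, in the spirit of~\cite{Brendle}.

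\begin{lemma}\label{lem:two-piece}
If $\gamma$ is an arc, then it meets the mirror at most once.
\end{lemma}

\begin{proof}
Otherwise one closed hemisphere, say $z\geq0$, contains two disjoint
compact pieces $M_1,M_2$ of $M$ with boundary in $z=0$. The function
$(1-\langle X,Y\rangle)/(z(X)z(Y))$ on $M_1\times M_2$ attains a
minimum $\mu>0$ at a pair $(X,Y)$ of interior points. Let $L$ be the
linear map of $\R^{n+1}$ that multiplies the last coordinate by
$1+\mu$. Then the function $\Phi=1-\langle L\,\cdot\,,\cdot\,\rangle$
is nonnegative on $M_1\times M_2$ and vanishes at $(X,Y)$.

The first-order conditions are
\[
 LY=X+s_1\nu_X,\qquad LX=Y+s_2\nu_Y,
\]
where $\nu_X,\nu_Y$ are unit normals. With $\lambda=2\mu+\mu^2$,
taking norms gives $s_1^2=\lambda z(Y)^2>0$ and
$s_2^2=\lambda z(X)^2>0$. For $u\in T_XM_1$ we have
$\langle Lu,Y\rangle=0$ and
\[
 s_2\langle Lu,\nu_Y\rangle=\langle Lu,LX\rangle=\lambda z(u)z(X).
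\]
Hence $\langle Lu,\nu_Y\rangle^2=\lambda z(u)^2=|Lu|^2-|u|^2$. So the
map $I$ sending $u$ to the component of $Lu$ in $T_YM_2$ is an
isometry.

Let $h_X,h_Y$ be the second fundamental forms. The Hessian of $\Phi$
at $(X,Y)$ is the nonnegative quadratic form
\[
 (u,v)\longmapsto|Iu-v|^2-s_1h_X(u,u)-s_2h_Y(v,v).
\]
Its restriction to the graph of $I$ is trace-free by minimality, and
hence zero. The graph of $I$ therefore lies in its kernel. Pairing
$(u,Iu)$ with $(u,0)$ gives $h_X=0$. By the formulas for the principal
curvatures in Section~\ref{sec:profiles}, $\nu_1=\nu_2=0$ at $X$; on
a wall, the corresponding component vanishes by orthogonality. Thus
$\nu=(0,0,\pm1)$, and $\langle\gamma,\nu\rangle=0$ gives $z(X)=0$.
This contradicts the fact that $X$ is an interior point.
\end{proof}

\begin{proposition}\label{prop:arcs}
If $\gamma$ is an arc and $M$ is neither the equator nor a Clifford
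product, then $\gamma$ has a subcritical point.
\end{proposition}

\begin{proof}
We may assume that neither endpoint is subcritical. Consider an
endpoint on the wall $y=0$. After a reflection, $z>0$ there. By
Lemma~\ref{lem:ivp}, the value $x^2=a/(n-1)$ would give a Clifford
product. Hence $a/(n-1)<x^2<1$ at this endpoint, and
Lemma~\ref{lem:concavity} applies with $(x_1,x_2,x_3)=(y,x,z)$.
From~\eqref{eq:slope} we obtain
\begin{equation}\label{eq:initial}
 \alpha_1(0)=w_0+w'(0)=\frac{a(1-w_0)}{1+b}>0,\qquad
 1+w'(0)=\frac{(n-1)(1-w_0)}{1+b}.
\end{equation}

Follow $\gamma$ as long as $\dot y$, $w$, $r$ and $\alpha_1$ are
positive. This piece is a graph over an interval $[0,t_1)$. On it we
have $-1<w'\leq w'(0)<0$ and $w''<0$, and hence $H\leq0$. We claim
that $r(t_1)=0$. Suppose that $r(t_1)>0$. The inequality $\alpha_1>0$
gives
\[
 w>(1-t)|w'|\geq r\,|w'(0)|,
\]
so $w(t_1)>0$. Since $D$ is bounded, \eqref{eq:speed} shows that
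$\dot y>0$ at $t_1$. The only remaining possibility is
$\alpha_1(t_1)=0$. But $\alpha_2\leq w+t-1=-r$, so this would give
$H(t_1)=-a\,\alpha_2(t_1)>0$. The claim follows.

So the piece ends on the mirror, with $w_1:=w(t_1)=1-t_1$. By strict
concavity,
\[
 w_1<w_0+w'(0)(1-w_1).
\]
In view of~\eqref{eq:initial}, this says that $w_1<a/(n-1)$. We have
shown that, from an endpoint on $y=0$, the curve reaches the mirror
with $y$ increasing, at a point where $x^2<a/(n-1)$. In the same way,
from an endpoint on $x=0$, it reaches the mirror with $x$ increasing,
at a point where $y^2<b/(n-1)$.

By Lemma~\ref{lem:two-piece}, both endpoints lead to the same point of
the mirror. If they lay on different walls, this point would satisfy
\[
 1=x^2+y^2<\frac{a+b}{n-1}<1.
\]
So both lie on the same wall, say $y=0$. Then $y$ attains its maximum
on $\gamma$ at the mirror. There $\dot y=0$ and $z=0$, and hence
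$\dot x=0$. The crossing is therefore orthogonal, and it is
subcritical because $0<x^2<a/(n-1)$.
\end{proof}

\subsection{Closed curves}

Now let $\gamma$ be closed and symmetric in the mirror. Since it is
embedded, it meets the mirror exactly twice, both times orthogonally.
By~\eqref{eq:graphs}, every critical point of $\zeta$ on $\gamma$ with
$\zeta>0$ is a nondegenerate maximum. So there is exactly one such
point, at a height $\zeta_0$. The upper half of $\gamma$ consists of
this point and two graphs $\phi_-<\phi_+$ over $[0,\zeta_0)$, with
\[
 \phi_\pm'(0)=0,\qquad
 \phi_\pm'(\zeta)\to\mp\infty\quad\text{as }\zeta\to\zeta_0.
\]
Neither graph is the constant solution $\phi_*$. Hence all their
critical points are nondegenerate. At a local maximum the value is
greater than $\phi_*$, and at a local minimum it is less than
$\phi_*$. Interchanging $x$ and $y$ replaces $\phi_\pm$ by
$\pi/2-\phi_\mp$.

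\begin{lemma}\label{lem:monotone}
Either $\phi_-'>0$ on $(0,\zeta_0)$, or $\phi_+'<0$ on $(0,\zeta_0)$.
\end{lemma}

\begin{proof}
Wherever the two slopes agree, \eqref{eq:graphs} gives
$\phi_+''<\phi_-''$, since $\beta$ is decreasing. They agree at
$\zeta=0$, so
\begin{equation}\label{eq:slopes}
 \phi_+'<\phi_-'\qquad\text{on }(0,\zeta_0).
\end{equation}
Suppose that the lemma fails. As the critical points are
nondegenerate, there are $\zeta_-,\zeta_+\in(0,\zeta_0)$ with
$\phi_-'(\zeta_-)<0<\phi_+'(\zeta_+)$. They are distinct
by~\eqref{eq:slopes}. After interchanging $x$ and $y$ if necessary, we
have $\zeta_-<\zeta_+$.

By~\eqref{eq:slopes}, $\phi_+'(\zeta_-)<0$. Let $\zeta_3$ be the first
zero of $\phi_+'$ after $\zeta_-$; then $\phi_-'(\zeta_3)>0$. Let
$(\zeta_1,\zeta_2)$ be the last component of $\{\phi_-'<0\}$ before
$\zeta_3$. Then $\phi_-$ is increasing on $[\zeta_2,\zeta_3]$.
Moreover, \eqref{eq:slopes} and $\zeta_2>\zeta_-$ show that
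$\phi_+'<0$ on $(\zeta_1,\zeta_3)$. Since $\zeta_1$ is a local maximum
of $\phi_-$ and $\zeta_3$ is a local minimum of $\phi_+$, we obtain
\[
 \phi_-(\zeta_2)<\phi_+(\zeta_3)<\phi_*<\phi_-(\zeta_1)<\phi_+(\zeta_1).
\]
Let $g_-$ and $g_+$ be the inverses of the decreasing functions
$\phi_-|_{[\zeta_1,\zeta_2]}$ and $\phi_+|_{[\zeta_1,\zeta_3]}$. Both
are defined on the interval $[\phi_+(\zeta_3),\phi_-(\zeta_1)]$, and
$g_+>g_-$ there. The derivative of $g_+-g_-$ tends to $-\infty$ at the
left endpoint and to $+\infty$ at the right endpoint. So $g_+-g_-$ has
an interior minimum. At that point $g_+'=g_-'$, and~\eqref{eq:graphs}
gives
\[
 g_+''-g_-''=\bigl(1+(g_+')^2\bigr)\bigl(k(g_-)-k(g_+)\bigr)<0,
\]
which is impossible at a minimum.
\end{proof}

\begin{proposition}\label{prop:closed}
If $\gamma$ is closed and symmetric in the mirror, then it has a
subcritical point.
\end{proposition}

\begin{proof}
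By Lemma~\ref{lem:monotone}, after interchanging $x$ and $y$ if
necessary, we have $\phi_-'>0$ on $(0,\zeta_0)$. Then also
$\phi_-''(0)>0$. Take $(x_1,x_2,x_3)=(z,y,x)$. Then $t=\tanh^2\zeta$,
and the graph of $\phi_-$ becomes
\[
 w=(1-t)\sin^2\phi_-,\qquad 0\leq t<t_1:=\tanh^2\zeta_0.
\]
On this interval $w$ and $r$ are positive, and
\[
 \alpha_1=w+(1-t)w'=(1-t)^2\frac{\dd}{\dd t}\sin^2\phi_->0.
\]
Since $w'\to+\infty$ as $t\to t_1$, Lemma~\ref{lem:concavity} rules
out $w(0)>b/(n-1)$. If $w(0)=b/(n-1)$, then $\gamma$ would be the
profile of a Clifford product, which is an arc. Thus
$0<y^2<b/(n-1)$ at the point where the graph of $\phi_-$ leaves the
mirror.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
(1) Let $1\leq a\leq\min\{4,n-3\}$, $b=1$ and $c=n-3-a$. Let $M_j$ be
generated by the curve $\gamma_j$ of Proposition~\ref{prop:hsiang},
together with its mirror image if $c=0$. By Lemma~\ref{lem:ivp}, $M_j$
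is a smooth closed minimal hypersurface. It is embedded because
$\gamma_j$ is a graph. Since $x>0$ on $\gamma_j$, it is diffeomorphic
to the product of $\Sphere^a$ with the hypersurface of
$\R^2\oplus\R^{c+1}$ generated by the planar curve $(y,z)$. This curve
is an embedded arc joining the two axes orthogonally, so it generates
a sphere of dimension $c+2=n-1-a$.

At the endpoint of $\gamma_j$ on $y=0$ we have $x=1/\cosh R_j$. For
large $j$ this point is subcritical, and $M_j$ is not algebraic by
Theorem~\ref{thm:criterion}. At the same point, $M_j$ has a principal
curvature of absolute value $z/x=\sinh R_j$. As these numbers are
unbounded, a subsequence of the $M_j$ is pairwise non-congruent.

(2) Equators and Clifford products are algebraic. In every other case,
the profile curve of $M$ has a subcritical point by
Proposition~\ref{prop:arcs} or Proposition~\ref{prop:closed}. Then $M$
is not algebraic by Theorem~\ref{thm:criterion}.
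\end{proof}

Our argument needs a point at which the profile curve meets a wall or
a mirror orthogonally, since this is what makes its continuation real.
It says nothing about closed profile curves without such a point. This
is the reason for the symmetry assumption in part~(2), and it leaves
the following problem open.

\begin{question}
Let $\gamma$ be any profile curve, not necessarily closed or embedded.
If $M_\gamma$ is algebraic, must it lie in a hyperplane or in a
quadratic cone?
\end{question}

\end{document}
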